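# Finite generation and modularity of special cycles on orthogonal Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an orthogonal Shimura variety over a totally real field, with one indefinite place. We prove that in every codimension the special cycles generate a finitely generated subgroup of the integral Chow group, and that their generating series is a Hilbert–Siegel modular form. Over $\mathbb Q$ we give explicit generators. We also show that, over $\mathbb Q$, the closures of the special cycles span a finite-dimensional subspace of the rational Chow group of a toroidal compactification. Finitely many boundary cycles therefore suffice to make their generating series modular.

## 1. Introduction

### 1.1 Setting

Let $F$ be a totally real field of degree $d$, with ring of integers $O$, different $\mathfrak d$, trace $\mathrm{Tr}$ and norm $\mathrm{Nm}$. *Definite* always means totally positive definite. Let $(V,Q)$ be a quadratic space over $F$ of signature $(n,2)$, $n\ge1$, at one real place and positive definite at the others. Put $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $L\subset V$ be an *even* $O$-lattice, meaning $Q(L)\subset O$, with dual $L^\vee=\{x:(x,L)\subset O\}$. Put
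$$\Gamma(L)=\{g\in \mathrm{SO}(V):\ g\text{ has trivial spinor norm},\ (g-1)L^\vee\subset L\}.$$

Fix a subgroup $\Gamma\subset\Gamma(L)$ of finite index. Let $D$ be the connected Hermitian domain of $V$, let $X=[\Gamma\backslash D]$, regarded over $\mathbb C$, and let $\omega$ be the class of the tautological line bundle. If $\Gamma$ is torsion free, $X$ is a smooth variety. In general it is a smooth quotient stack, and $\mathrm{CH}^r(X)$ is its integral Chow group [EG].

A definite subspace $U\subset V$ gives a finite map $\iota_U:X_U=[\Gamma_U\backslash D_U]\to X$. Here $D_U$ is the locus orthogonal to $U$ and $\Gamma_U$ is the pointwise stabilizer of $U$. If $x\in V^r$ spans $U$, put
$$Z(x)=(-\omega)^{r-\dim U}\,\iota_{U*}[X_U]\in\mathrm{CH}^r(X).$$
For totally positive semidefinite $T\in\mathrm{Sym}_r(F)$ and $\mu\in(L^\vee/L)^r$, Kudla's special cycle is $Z(T,\mu)=\sum Z(x)$. The sum runs over the finitely many $\Gamma$-orbits of $x\in\mu+L^r$ with definite span and $\frac12((x_i,x_j))=T$. Let $\mathrm{SC}^r(X)\subset \mathrm{CH}^r(X)$ be the subgroup generated by all $Z(T,\mu)$.

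### 1.2 Previous results

* **$F=\mathbb Q$.** The space $\mathrm{SC}^r(X)\otimes\mathbb C$ was shown to be finite-dimensional by Borcherds [Bo] for $r=1$, by W. Zhang [Zh] for $r=2$, and by Raum [R1] for $r<5$. Bruinier and Raum [BR] proved Kudla's modularity conjecture, and hence finite-dimensionality, for all $r$. Howard and Madapusi [HM] extended this to integral models. These theorems have rational coefficients, so they control neither torsion nor denominators.

* **$F\ne\mathbb Q$.** Yuan, Zhang and Zhang [YZZ] proved modularity for $r=1$, and for all $r$ assuming convergence. Kudla [K3] and Maeda [Ma] proved it assuming the Beilinson–Bloch conjecture. Raum [R2] recently settled the *unitary* conjecture over all CM fields. He remarks that his method can likely be adapted to the orthogonal case, but leaves that case open. Pollack's convergence theorem [P2] covers symplectic groups over $\mathbb Q$.

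* **Compactifications.** Kudla [K2] asked for boundary corrections that make the series modular on a toroidal compactification. The survey [GT] states this as Conjecture 2.2 and lists it as open in general. The known cases it records are divisors (see [BZ]) and zero-cycles [BRZ].

### 1.3 New results

**Theorem A.** *For every $F$ and every $r$, the abelian group $\mathrm{SC}^r(X)$ is finitely generated. If $F=\mathbb Q$, it is generated by $\omega^r$ and the classes $\omega^{r-j}Z(T,\mu)$, where $1\le j\le r$ and $T$ is positive definite of size $j$ with*
$$\det T\le\Big(\gamma_j\,\frac{n+6}{12}\Big)^{j}.$$
*Here $\gamma_j$ is Hermite's constant. The bound does not depend on $L$ or $\Gamma$.*

**Theorem B.** *For every $F$, $r$ and $\mu$, the series*
$$\sum_T Z(T,\mu)\exp\Big(2\pi i\sum_{\sigma:F\to\mathbb R}\mathrm{tr}(\sigma(T)\tau_\sigma)\Big)$$
*converges absolutely in $\mathrm{SC}^r(X)\otimes\mathbb C$. It is a Hilbert–Siegel modular form of genus $r$ and parallel weight $1+n/2$. The same holds for Kudla's adelic series on the Shimura variety of $\mathrm{GSpin}(V)$, for every Schwartz function.*

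Now let $F=\mathbb Q$ and let $\Gamma$ be neat. Let $\overline X$ be any smooth projective toroidal compactification of $X$, and $\overline\omega$ any extension of $\omega$. Define $\overline Z(x)$ and $\overline Z(T,\mu)$ as above, using $\overline\omega$ and the Zariski closure of $\iota_U(X_U)$.

**Theorem C.** *For every $r$, the classes $\overline Z(T,\mu)$ span a finite-dimensional subspace of $\mathrm{CH}^r(\overline X)_{\mathbb Q}$. There are finitely many cycles $Y_i$ supported on $\overline X\smallsetminus X$, and rational numbers $a_i(T,\mu)$, such that the classes*
$$\overline Z(T,\mu)+\sum_i a_i(T,\mu)\,Y_i$$
*are the Fourier coefficients of a Siegel modular form of genus $r$ and weight $1+n/2$ for the Weil representation of $L$.*

Theorem B is Kudla's orthogonal modularity conjecture over totally real fields. Theorem C proves Conjecture 2.2 of [GT] as stated there, with rational Chow groups. Our corrections are not given by explicit formulas. We do not treat spaces that are indefinite at several places.

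### 1.4 Method

Following [Zh], we write Fourier–Jacobi coefficients as push-forwards of series of divisors. We prove two Sturm bounds, one modulo $p$ and one archimedean, whose constants do not depend on the discriminant of the lattice. An integral modularity theorem for divisors then gives exact relations that lower $\det T$.

Induction on the determinant combined with a quantitative Sturm bound is an idea of Pollack [P1, P2]. Adding a definite lattice is the embedding trick of Borcherds and [YZZ]. Proposition 3.2 uses Sturm's norm argument [St], and is close in spirit to the specialization to torsion points in [RR]. Lemma 4.1 follows the use of Eichler transvections in [GHS].

## 2. Preliminaries

### 2.1 Weil representations

Write $t\ge0$ if $t\in F$ is zero or totally positive, and put $q^t=\exp(2\pi i\sum_\sigma\sigma(t)\tau_\sigma)$. Fix a fractional ideal $\mathfrak b$ and put $\mathfrak c=\mathfrak b^2$. Let
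$$\Delta=\mathrm{SL}_2(F)\cap\begin{pmatrix}O&(\mathfrak{cd})^{-1}\\ \mathfrak{cd}&O\end{pmatrix},$$
and let $\widetilde\Delta$ be its metaplectic double cover. For any nondegenerate quadratic space $W$, the group $\widetilde\Delta$ acts on the Schwartz space $S(W\otimes\mathbb A_f)$ by the finite part $\rho_W$ of the Weil representation. We use the following standard facts [We].

**(W1)** The representation $\rho_W$ is unitary and its orbits are finite. Moreover $\rho_{W\perp W'}=\rho_W\otimes\rho_{W'}$ and $\rho_{W(-1)}=\overline{\rho_W}$.

**(W2)** Up to a root of unity, each $\rho_W(\gamma)$ is a tensor product of local operators. Let $\psi_v$ be the local additive character, of conductor $\mathfrak d_v^{-1}$. The operator at $v$ is a product of operators of two kinds:

* multiplication by $\psi_v(bQ(x))$, with $b\in(\mathfrak{cd})_v^{-1}$;
* the unitary Fourier transform for $\psi_v((x,y)/c)$, with $c$ a generator of $(\mathfrak{cd})_v$.

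Call a lattice $N\subset W$ *$\mathfrak c$-even* if $Q(N)\subset\mathfrak c$, and put $N^\#=\{x:(x,N)\subset\mathfrak c\}$. If $M$ is even, then $\mathfrak bM$ is $\mathfrak c$-even and $(\mathfrak bM)^\#=\mathfrak bM^\vee$. Let $S(N)$ be the span of the characteristic functions $1_\mu$ of the adelic cosets $\mu+\widehat N$, for $\mu\in N^\#/N$. It is $\widetilde\Delta$-stable by (W2).

Let $k>0$ with $2k\equiv\operatorname{rank}N\pmod 2$. Let $\mathrm{Mod}_k(N)$ be the space of linear maps $f$ from $S(N)$ to holomorphic Hilbert modular forms of parallel weight $k$ such that
$$f(\rho_W(\gamma)\varphi)|_k\gamma=f(\varphi)\qquad(\gamma\in\widetilde\Delta).$$
Write $f_\mu=f(1_\mu)=\sum_{t\ge0}a(t,\mu)q^t$. Only exponents $t\in Q(\mu)+\mathfrak c$ occur. Let $\mathrm{Mod}_k(N,\mathbb Z)$ be the subgroup on which all $a(t,\mu)$ are integers.

If $N$ is definite of rank $m$, its theta series $\varphi\mapsto\sum_x\varphi(x)q^{Q(x)}$ lies in $\mathrm{Mod}_{m/2}(N)$. The lattice $E=E_8\otimes O$ is a sum of four hyperbolic planes at every finite place. Hence $S(\mathfrak bE)$ is the trivial one-dimensional representation. We write $\theta=1+\cdots$ for the theta series of $\mathfrak bE$, which has weight $4$.

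### 2.2 Three results that we quote

Let $M$ be an even lattice in a space $W$ of signature $(m,2)$, $m\ge1$, at one place and positive definite at the others. Let $Y$ be the quotient of its domain by a finite index subgroup $\Gamma'\subset\Gamma(M)$. For $\varphi\in S(\mathfrak bM)$ put
$$\Theta_Y(\varphi)=-\varphi(0)\,\omega+\sum_{\substack{w\in\Gamma'\backslash W\\ Q(w)\text{ totally positive}}}\varphi(w)Z(w)\,q^{Q(w)}.$$
This series has coefficients in $\mathrm{Pic}(Y)=\mathrm{CH}^1(Y)$.

**(I)** ([YZZ, Theorem 1.3]; [Bo] for $F=\mathbb Q$.) For every homomorphism $\lambda:\mathrm{Pic}(Y)\to\mathbb C$, we have $\lambda(\Theta_Y)\in\mathrm{Mod}_{1+m/2}(\mathfrak bM)$.

**(II)** ([YZZ, Theorem 1.2]; [Zh] for $F=\mathbb Q$.) Apply a linear functional on the complex Chow group to Kudla's genus $r$ series. If the result converges absolutely, it is a modular form of weight $1+n/2$.

**(III)** ([Kn]; see also [PR].) If $W$ is as above and $\dim W\ge8$, every arithmetic subgroup of $\mathrm{Spin}(W)(F)$ is a congruence subgroup.

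The paper [YZZ] is written adelically. On each connected component, an adelic weighted cycle is a sum $\sum_x\varphi(x)Z(x)$ for a Schwartz function $\varphi$ [K1, §5]. Every such $\varphi$ is a combination of coset functions for a small enough $L$. Pull-back to a finite cover preserves these sums and is injective on $\mathrm{CH}^r\otimes\mathbb C$. So, with complex coefficients, the adelic statements are equivalent to ours taken for all $L$ and $\Gamma$.

## 3. Sturm bounds independent of the discriminant

### 3.1 Modulo $p$

Let $R\subset\overline{\mathbb Q}\subset\mathbb C$ be a valuation ring over a prime $p$. Its residue field is $\overline{\mathbb F}_p$. For a $q$-series $f$ over $R$, let $\bar f$ be its reduction. Let $\operatorname{ord}\bar f$ be the least trace of an exponent occurring in $\bar f$, with $\operatorname{ord}0=\infty$. This order is additive in products.

**Lemma 3.1.** *There is a constant $\kappa$, depending only on $\Delta$, with the following property. If $f$ is a scalar modular form for $\Delta$ of integral weight $k\geq1$, with coefficients in $R$ and $\bar f\ne0$, then $\operatorname{ord}\bar f\le\kappa k$. For $\Delta=\mathrm{SL}_2(\mathbb Z)$ one can take $\kappa=1/12$.*

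*Proof.* The last assertion is Sturm's theorem [St]. In general we count leading exponents, as in the theory of Okounkov bodies. Order the group $F$ lexicographically, with the trace as first coordinate.

Put $a_0=0$ and choose $a_1,\dots,a_d\in O$ whose squares form a $\mathbb Q$-basis of $F$. For a large integer $l$, each $a_i$ is the unique shortest vector of $a_i+lO$. The forms
$$g_i=\Big(\sum_{x\in a_i+lO}q^{x^2}\Big)^2$$
have weight one for a fixed congruence subgroup $\Delta'\subset\Delta$. They have integer coefficients and leading term $q^{t_i}$, where $t_i=2a_i^2$. The forms of weight $K\ge1$ for $\Delta'$ form a space of dimension at most $cK^d$, for some constant $c$. None of these choices depends on $p$.

Let $t=\sum_{i\geq1} c_it_i$ be the leading exponent of $\bar f$. We may assume $c_*=\max|c_i|>0$. For a large integer $H$, consider the monomials $f^ag_0^{b_0}\cdots g_d^{b_d}$ of weight $(d+1)H$ such that

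* $0\le b_i<H$ for $i\ge1$, and
* $a$ is a multiple of $\lceil H/c_*\rceil$ with $0\le a\le H/k$.

Their reductions have pairwise distinct leading exponents $at+\sum b_it_i$. So these monomials are linearly independent over $\overline{\mathbb Q}$, and hence over $\mathbb C$. There are at least $(c_*/k+o(1))H^d$ of them. Therefore $c_*\le c(d+1)^dk$, which bounds $\mathrm{Tr}\,t$ as required. ∎

**Proposition 3.2.** *Let $N$ be $\mathfrak c$-even of rank $m$ and of any signature. Put $B=\kappa(k+m/2)$. Let $A$ be an abelian group and $f\in\mathrm{Mod}_k(N,\mathbb Z)\otimes A$. Then every Fourier coefficient of $f$ is a $\mathbb Z$-linear combination of the coefficients $a(s,\mu)$ with $\mathrm{Tr}\,s\le B$.*

*Proof.* We first prove the following claim.

$(*)$ If $f\in\mathrm{Mod}_k(N,\mathbb Z)$ and $p$ divides every $a(s,\mu)$ with $\mathrm{Tr}\,s\le B$, then $p$ divides every coefficient of $f$.

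Suppose instead that $\bar f_\mu\ne0$ for some $\mu$. A subscript $p$ denotes the part at the places above $p$, and a superscript $p$ the part away from them.

*Step 1: gluing at $p$.* Diagonalize $N\otimes F$ and use weak approximation. This gives a definite $\mathfrak c$-even lattice $N'$ of rank $m$ with $N'_p=N_p(-1)$. The lattice
$$G=\{(x,y)\in N_p^\#\times N_p^\#:\ x-y\in N_p\}\supset N_p\perp N'_p$$
is $\mathfrak c$-even and satisfies $G^\#=G$.

Let $\mathcal E\subset S(N\perp N')$ be the free $R$-module of functions $1_G\otimes\varphi^p$ with $\varphi^p$ taking values in $R$. The operators in (W2) above $p$ fix $1_G$. Those away from $p$ have matrix entries in $R$. So $\widetilde\Delta$ acts on $\mathcal E$, through a finite group $\mathcal G$.

Let $g$ be the tensor product of $f$ with the theta series of $N'$. It has integral weight $k+m/2$. For $\varphi\in\mathcal E$, the form $g(\varphi)$ has coefficients in $R$, and $\operatorname{ord}\overline{g(\varphi)}>B$.

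*Step 2: a nonzero reduction.* Let $N''\supset N'$ be the lattice equal to $N_p^\#$ at $p$ and to $N'$ elsewhere. Choose $y\in N''$ with $y_p\equiv\mu_p \pmod{N_p}$. Replace $N'$ by $\ell^jN'$ for a prime $\ell\ne p$; this changes nothing at $p$. Let $\varphi^p$ be the characteristic function of the coset of $(\mu^p,y^p)$. Then
$$g(1_G\otimes\varphi^p)=\sum_{z\in y+\ell^jN''}f_{(z_p,\,\mu^p)}\;q^{Q(z)}.$$
For large $j$, every $z\neq y$ in this sum has $\mathrm{Tr}\,Q(z)>\mathrm{Tr}\,Q(y)+\operatorname{ord}\bar f_\mu$. The reduction of the sum is then nonzero.

*Step 3: the norm.* By Step 2, for each $\gamma\in\mathcal G$ the condition $\overline{g(\gamma\varphi)}=0$ defines a proper subspace of $\mathcal E\otimes_R\overline{\mathbb F}_p$. Since $\overline{\mathbb F}_p$ is infinite, some $\varphi$ avoids all these subspaces. The product $\prod_{\gamma\in\mathcal G}g(\gamma\varphi)$ is a form for $\Delta$ of weight $|\mathcal G|(k+m/2)$. Its reduction is nonzero and has order greater than $|\mathcal G|B$. This contradicts Lemma 3.1 and proves $(*)$.

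Now consider the map from $\mathrm{Mod}_k(N,\mathbb Z)$ to the finite rank free group that records the coefficients with $\mathrm{Tr}\,s\le B$. By $(*)$ for all $p$, it is injective with torsion-free cokernel. So it has a left inverse. Thus each coefficient functional is an integral combination of those with $\mathrm{Tr}\,s\le B$. These identities persist after tensoring with $A$. ∎

### 3.2 The archimedean bound

**Proposition 3.3.** *There are constants $B'$ and $C$, depending only on $\Delta$ and $k$, with the following property. For every $\mathfrak c$-even $N$, every $f\in\mathrm{Mod}_k(N)$ and every totally positive $t$,*
$$\|a(t)\|^2\le C\,(1+\mathrm{Nm}(t)^{2k})\sum_{\mathrm{Tr}\,s\le B'}\|a(s)\|^2,\qquad\text{where }\|a(t)\|^2=\sum_\mu|a(t,\mu)|^2 .$$

*Proof.* All implied constants depend only on $\Delta$ and $k$. Regard $f$ as the vector $(f_\mu)$ and write $\tau=x+iy$. By (W1), the function $\Phi(\tau)=\|f(\tau)\|^2\,\mathrm{Nm}(y)^k$ is $\Delta$-invariant.

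Reduction theory gives finitely many $g_i\in\mathrm{SL}_2(F)$ and a compact set $\mathcal K$ with two properties. Every point is $\Delta$-equivalent to a point of $\mathcal K$ or of some $g_i\{\mathrm{Nm}\,y\ge1\}$. Every point of $g_i\{\mathrm{Nm}\,y=1\}$ is $\Delta$-equivalent to a point of $\mathcal K$.

Put $S=\max_{\mathcal K}\Phi$. Then $\|f|_kg_i\|^2\le S$ on $\{\mathrm{Nm}\,y=1\}$. If $\mathrm{Nm}\,y_0=1$, the function $z\mapsto(f|_kg_i)(x+zy_0)$ is bounded and holomorphic on $\mathrm{Im}\,z\ge1$. By the maximum principle, $\|f|_kg_i\|^2\le S$ on all of $\{\mathrm{Nm}\,y\ge1\}$.

The entries of the matrices $g\in\bigcup g_i^{-1}\Delta$ lie in a fixed fractional ideal. Hence $\mathrm{Nm}(\mathrm{Im}\,g\tau)\ll\max(\mathrm{Nm}(y),\mathrm{Nm}(y)^{-1})$ for all such $g$. It follows that
$$\|f(\tau)\|^2\ll S\,(1+\mathrm{Nm}(y)^{-2k})\quad\text{for all }\tau.\tag{3.1}$$

Let $\Pi$ be a fundamental parallelepiped for $(\mathfrak{cd})^{-1}\subset\mathbb R^d$. By Parseval's identity, the mean of $\|f(x+iy)\|^2$ over $x\in\Pi$ is
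$$I(y)=\sum_s\|a(s)\|^2e^{-4\pi\mathrm{Tr}(sy)}.$$

We claim that $S\ll I(2)$. If not, there is a sequence $f_j$, for varying lattices, with $S=1$ and $I(2)\to0$. Choose $\tau_j\in\mathcal K$ where $\Phi=1$, and a unit vector $e_j$ parallel to $f_j(\tau_j)$. The scalar functions $\langle f_j,e_j\rangle$ are locally uniformly bounded by (3.1), and their maximal absolute values on $\mathcal K$ are bounded below. By Montel's theorem a subsequence has a nonzero holomorphic limit. But their $L^2$-norms on $\Pi+i[2,3]^d$ tend to zero. This is a contradiction.

The claim and (3.1) give $I(1)\le C_1I(2)$. Choose $B'$ with $C_1e^{-4\pi B'}\le\frac12$. The terms with $\mathrm{Tr}\,s>B'$ contribute at most $e^{-4\pi B'}I(1)\le\frac12I(2)$ to $I(2)$. Hence
$$S\ll I(2)\le2\sum_{\mathrm{Tr}\,s\le B'}\|a(s)\|^2 .$$
Finally $\|a(t)\|^2\le e^{4\pi d}I(t^{-1})\ll S(1+\mathrm{Nm}(t)^{2k})$ by (3.1). ∎

## 4. Modularity of divisors with integer coefficients

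Let $M$, $W$, $\Gamma'$ and $Y$ be as in §2.2, and put $\widetilde M=M\perp E$.

**Lemma 4.1.** *Every character of finite order of $\Gamma(\widetilde M)$ is trivial.*

*Proof.* Let $K_v\subset\mathrm{Spin}(\widetilde M\otimes F_v)$ be the group of $g$ with $(g-1)\widetilde M_v^\vee\subset\widetilde M_v$. By (III) and strong approximation, the pull-back of our character to the spin group extends to a continuous character of $\prod_vK_v$. So it suffices to show that every character $\chi$ of $K_v$ is trivial.

Write $\widetilde M_v=M_0\perp H^4$, where $H$ is the hyperbolic plane. The Chevalley group $\mathrm{Spin}(H^4)(O_v)$ is perfect and contains the kernel of $\mathrm{Spin}\to\mathrm{SO}$. So $\chi$ is trivial on it, and factors through the image $\overline K_v$ of $K_v$ in $\mathrm{SO}$.

Let $e,f$ be the standard isotropic basis of one of the four planes, in either order. For $a\in\widetilde M_v$ orthogonal to $e$ and $f$, the Eichler transvection
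$$t(e,a):x\mapsto x-(a,x)e+(e,x)a-Q(a)(e,x)e$$
lies in $\overline K_v$ and is additive in $a$. Let $\mathcal T$ be the group generated by all of these. Below, $e',f'$ is the basis of a second plane.

*(a) $\chi$ is trivial on $\mathcal T$.* Let $b,c\in\widetilde M_v$ be orthogonal to both planes and put $g=t(e',b)$. Since $g\,t(e,a)g^{-1}=t(e,ga)$, the character kills $t(e,ga-a)$. We have
$$gc-c=-(b,c)e',\qquad gf'-f'=b-Q(b)e'.$$
We can arrange $(b,c)=1$, and we can interchange $e'$ and $f'$. So these differences generate the orthogonal complement of $e,f$ in $\widetilde M_v$.

*(b) Let $x,x'\in\widetilde M_v^\vee$ be primitive, with $Q(x)=Q(x')$ and $x-x'\in\widetilde M_v$. Then $x'\in\mathcal Tx$.* We first move $x$ so that $(x,e)=1$. The transvection $t(f,a)$ changes $(x,e)$ by $-(a,x)-Q(a)(f,x)$. There are three cases.

* If $x$ pairs to a unit with a basis vector of another plane, take $a$ to be a suitable multiple of that vector.
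* If $x$ pairs to a unit with $e$ or $f$, make the same move with the planes interchanged. This leads to the first case.
* Otherwise choose $a\in M_0$ with $(a,x)$ a unit. Applying $t(f,a)$ leads to the second case.

Do the same for $x'$. We still have $x'-x\in\widetilde M_v$. Let $a$ be its component orthogonal to $e,f$. Then $t(e,a)x$ and $x'$ differ by a multiple of $e$, pair to $1$ with $e$, and have the same norm. So they are equal.

*(c) If $g$ is an isometry with $(g-1)\widetilde M_v^\vee\subset\widetilde M_v$, then $g\in\mathcal T\cdot \mathrm O(H^4)$.* We use induction on the rank of $M_0$. Take a primitive anisotropic $x\in M_0^\vee$. By (b) we may assume $gx=x$. The dual of $M_1=\widetilde M_v\cap x^\perp$ is the orthogonal projection of $\widetilde M_v^\vee$. Hence $(g-1)M_1^\vee\subset M_1$. The induction hypothesis applies to $M_1=(M_0\cap x^\perp)\perp H^4$.

For $g\in\overline K_v$, the factor in $\mathrm O(H^4)$ has determinant one and trivial spinor norm. It therefore comes from $\mathrm{Spin}(H^4)(O_v)$, and $\chi(g)=1$. ∎

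**Proposition 4.2.** *The series $\theta\cdot\Theta_Y$ is the expansion of an element of $\mathrm{Mod}_{5+m/2}(\mathfrak bM,\mathbb Z)\otimes\mathrm{Pic}(Y)$.*

*Proof.* Let $\widetilde Y=[\Gamma(\widetilde M)\backslash\widetilde D]$, where $\widetilde D$ is the domain of $\widetilde M$. By the Kummer sequence, the $l$-torsion of $\mathrm{Pic}(\widetilde Y)$ is a quotient of $\mathrm{Hom}(\Gamma(\widetilde M),\mu_l)$. By Lemma 4.1, $\mathrm{Pic}(\widetilde Y)$ is torsion free.

It therefore injects into $\mathrm{Pic}(Y')$, where $Y'$ is a smooth variety that is finite étale over $\widetilde Y$. By Kazhdan's property (T), $b_1(Y')=0$. So a smooth compactification of $Y'$ has $b_1=0$, and $\mathrm{Pic}(Y')$ is finitely generated. Thus $\mathrm{Pic}(\widetilde Y)$ is free of finite rank. Applying (I) to its coordinate functions gives
$$\Theta_{\widetilde Y}\in\mathrm{Mod}_{5+m/2}(\mathfrak b\widetilde M,\mathbb Z)\otimes\mathrm{Pic}(\widetilde Y).$$

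The map $\varphi\mapsto\varphi\otimes1_{\mathfrak bE}$ identifies the representations $S(\mathfrak bM)$ and $S(\mathfrak b\widetilde M)$. It remains to check that the usual pull-back formula along $j:Y\to\widetilde Y$ holds integrally:
$$j^*\Theta_{\widetilde Y}(\varphi\otimes1_{\mathfrak bE})=\theta\cdot\Theta_Y(\varphi).$$
The constant terms agree. For $t\neq0$, the $t$-th divisor on $\widetilde Y$ is the locally finite sum of the smooth branches $\widetilde D_{(w,e)}$ with multiplicities $\varphi(w)$, where $e\in\mathfrak bE$ and $Q(w)+Q(e)=t$.

* If $w\ne0$, the branch meets the domain of $W$ transversally in $D_w$ when $Q(w)$ is totally positive, and misses it otherwise.
* If $w=0$, the branch contains the domain of $W$, and $\Gamma'$ fixes $e$. The branch contributes the pull-back of its normal bundle. This bundle is $\omega^{-1}$, because the branch is the zero locus of the section $(\,\cdot\,,e)$ of $\omega^{-1}$. The isomorphism is algebraic by GAGA and Koecher's principle on the quotient of the branch, which has dimension at least $8$.

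Adding these contributions gives the formula. ∎

## 5. Descent and the proof of Theorem A

### 5.1 Indexing by projective modules

Since $O$ need not be principal, we enlarge the set of indices. A *datum* of rank $r$ is a triple $\xi=(P,T,\mu)$. Here $P$ is a projective $O$-module of rank $r$, $T:P\to F$ is a totally positive semidefinite quadratic form, and $\mu:P\to L^\vee/L$ is $O$-linear.

Let $\Omega(\xi)$ be the set of $O$-linear lifts $x:P\to L^\vee$ of $\mu$ such that $Q\circ x=T$ and $x(P)$ has definite span. Define $Z(x)$ as in §1.1 and put
$$Z(\xi)=\sum_{x\in\Gamma\backslash\Omega(\xi)}Z(x).$$
This depends only on the isomorphism class of $\xi$. For $P=O^r$ it is $Z(T,\mu)$. We say that $\xi$ *occurs* if $\Omega(\xi)\neq\emptyset$.

If $\xi$ occurs, every $x\in\Omega(\xi)$ kills the radical of $T$. Dividing by the radical gives a definite datum $\bar\xi$ of some rank $j$, and
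$$Z(\xi)=(-\omega)^{r-j}Z(\bar\xi).\tag{5.1}$$

For definite $\xi$, let $\delta(\xi)=\delta(P)$ be the Gram determinant of the $\mathbb Z$-lattice $P$ for the trace of the bilinear form of $T$. We put $\delta(0)=1$. Fix a set $\mathcal C$ of representatives of the ideal classes. In §§5–6, implied constants may depend on $L$ and $r$.

**Lemma 5.1.** *Consider definite data $\xi$ of rank $r\ge1$ that occur.*

*(a) The numbers $\delta(\xi)$ are bounded away from zero. Only finitely many isomorphism classes have $\delta(\xi)$ below a given bound.*

*(b) There is a decomposition $P\cong P'\oplus\mathfrak b^{-1}$ of $O$-modules, with $\mathfrak b\in\mathcal C$, such that $\delta(P')\le C_0\,\delta(\xi)^{1-1/r}$. Here $C_0$ depends only on $F$ and $r$. For $F=\mathbb Q$ one can take $C_0=\gamma_r$.*

*Proof.* (a) The trace form has bounded denominators, because $P$ embeds in $L^\vee$. This gives the lower bound. By Hermite's theorem it also leaves finitely many $\mathbb Z$-lattices of bounded determinant. An element $\alpha\in O$ acts on such a lattice with operator norm $\max_\sigma|\sigma(\alpha)|$, so there are finitely many possible $O$-module structures. The module structure and the trace form determine $T$. There are finitely many $\mu$.

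(b) Let $P^*$ be the dual of $P$ for the trace form. Minkowski's theorem gives $0\neq v\in P^*$ with $\mathrm{Tr}\,T(v)\ll\delta(\xi)^{-1/(dr)}$. By the inequality of arithmetic and geometric means, $\delta(Ov)\ll\delta(\xi)^{-1/r}$.

Put $P'=P\cap v^\perp$. The projection of $P$ to $Fv$ is dual to $P^*\cap Fv$. Hence
$$\delta(P')=\delta(P)\,\delta(P^*\cap Fv)\le\delta(P)\,\delta(Ov).$$
The quotient $P/P'$ is projective of rank one, so it splits off. For $F=\mathbb Q$, a shortest $v$ satisfies $\delta(\mathbb Zv)\le\gamma_r\delta(\xi)^{-1/r}$. ∎

### 5.2 Fourier–Jacobi coefficients

Let $1\le r\le n$. Fix $\mathfrak b\in\mathcal C$ and a definite datum $\xi'=(P',T',\mu')$ of rank $r-1$ that occurs. The lattice $\Lambda=\ker\mu'$ embeds in $L$, so it is even. Put
$$N=\mathfrak bL\perp\mathfrak b\Lambda(-1),\qquad k=\frac{n+3-r}2 .$$
Then $N$ is $\mathfrak c$-even of rank $n+1+r$.

For $\nu\in\mathfrak bL^\vee/\mathfrak bL$, $u\in\mathfrak b\Lambda^\vee$ and $t\ge0$, define a datum $\xi(\nu,u,t)$ on $P'\oplus\mathfrak b^{-1}$ by
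$$T(a,b)=T'(a+bu)+b^2t,\qquad\mu(a,b)=\mu'(a)+b\nu .$$

Every occurring datum on $P'\oplus\mathfrak b^{-1}$ that extends $\xi'$ has this form. Indeed, a lift is given by $(a,b)\mapsto x(a)+by$, with $x\in\Omega(\xi')$ and $y\in\mathfrak bL^\vee$. Write $y=x(u)+w$ with $w$ orthogonal to $x(P')$. Then $(u,\Lambda)\subset\mathfrak b$, and we take $t=Q(w)$.

For $t\neq0$ we have
$$\delta(\xi(\nu,u,t))=c_{\mathfrak b}\,\mathrm{Nm}(t)\,\delta(\xi'),\tag{5.2}$$
where $c_{\mathfrak b}$ depends only on $\mathfrak b$. For $F=\mathbb Q$ and $\mathfrak b=\mathbb Z$ it equals $2$.

**Proposition 5.2.** *The series $h_{\nu,u}=\sum_{t\ge0}Z(\xi(\nu,u,t))q^t$ depends only on the class of $(\nu,u)$ in $N^\#/N$. The vector $h=(h_{\nu,u})$ has the following properties.*

*(a) For every homomorphism $\lambda:\mathrm{CH}^r(X)\to\mathbb C$, we have $\lambda(h)\in\mathrm{Mod}_k(N)$.*

*(b) The series $\theta h$ is the expansion of an element of $\mathrm{Mod}_{k+4}(N,\mathbb Z)\otimes\mathrm{CH}^r(X)$.*

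*Proof.* For $x\in\Omega(\xi')$, let $U$ be the span of $x(P')$. Put $W=U^\perp$ and $M=L\cap W$. The dual $M^\vee$ is the projection of $L^\vee$ to $W$. Hence $\Gamma(M)$ is the pointwise stabilizer of $U$ in $\Gamma(L)$, and $\Gamma_U$ has finite index in it. So (I) and Proposition 4.2 apply to $X_U$, whose dimension is $n-r+1\ge1$.

Define $J_x:S(N)\to S(W\otimes\mathbb A_f)$ by
$$(J_x\varphi)(w)=\int_{\Lambda\otimes\mathbb A_f}\varphi(w+x(z),z)\,dz,\qquad\mathrm{vol}(\mathfrak b\widehat\Lambda)=1 .$$
The space of $N$ is $W\perp U\perp U(-1)$, and $J_x$ contracts the last two tensor factors by their invariant pairing. By (W1) it commutes with $\widetilde\Delta$. Moreover
$$(J_x1_{(\nu,u)})(w)=1_{\nu+\mathfrak b\widehat L}(w+x(u)).$$
This function is either zero or one of the basis functions of $S(\mathfrak bM)$. So $J_x$ maps $S(N)$ to $S(\mathfrak bM)$ by an integer matrix.

The elements of $\Omega(\xi(\nu,u,t))$ correspond to pairs $(x,w)$ with $x\in\Omega(\xi')$, $w\in W$, $Q(w)=t$ and $w+x(u)\in\nu+\mathfrak bL$. When $t=0$ we must have $w=0$. Summing first over the $\Gamma_U$-orbits of $w$ gives
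$$h_{\nu,u}=\sum_{x\in\Gamma\backslash\Omega(\xi')}\iota_{U*}\,\Theta_{X_U}(J_x1_{(\nu,u)}).\tag{5.3}$$
This is a finite sum. Now (a) follows from (I), and (b) follows from Proposition 4.2. ∎

Take a constant $\kappa$ in Lemma 3.1 that works for all $\mathfrak b\in\mathcal C$. Since $k+4+\frac12\operatorname{rank}N=n+6$, we put $B=\kappa(n+6)$.

**Corollary 5.3.** *Let $\xi$ be a definite datum of rank $r\geq1$. Then $Z(\xi)$ is a $\mathbb Z$-linear combination of classes $Z(\eta)$ of rank $r$, where each $\eta$ is degenerate or satisfies*
$$\delta(\eta)\le C_2\,\delta(\xi)^{1-1/r}.$$
*Here $C_2$ depends only on $F$, $n$ and $r$. For $F=\mathbb Q$ one can take $C_2=2\gamma_r(n+6)/12$.*

*Proof.* We may assume that $\xi$ occurs, so $r\le n$. Choose $P'$ as in Lemma 5.1(b), and let $\xi'$ be the restriction of $\xi$ to it. Then $Z(\xi)$ is a coefficient of $h$.

Let $A_0$ be the group generated by the coefficients of $h$ at exponents $s$ with $\mathrm{Tr}\,s\le B$. The coefficients of $\theta h$ at these exponents lie in $A_0$. By Propositions 5.2(b) and 3.2, all coefficients of $\theta h$ lie in $A_0$. The formal inverse of $\theta$ has integer coefficients, so all coefficients of $h$ lie in $A_0$. The bound now follows from (5.2) and Lemma 5.1(b). ∎

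*Proof of Theorem A.* We show by induction on $r$ that the group generated by all $Z(\xi)$ of rank $r$ is finitely generated. This group contains $\mathrm{SC}^r(X)$. The case $r=0$ is trivial.

By (5.1) and induction, the degenerate data generate a finitely generated group. If $\xi$ is definite and $\delta(\xi)>C_2^r$, Corollary 5.3 expresses $Z(\xi)$ through degenerate data and data with strictly smaller $\delta$. By Lemma 5.1(a), this process terminates, and only finitely many classes with $\delta\le C_2^r$ remain.

For $F=\mathbb Q$, every $P$ is free and $\delta=\det(2T)$. So the condition $\delta\le C_2^r$ reads $\det T\le(\gamma_r(n+6)/12)^r$. Applying this in each rank $j\le r$, together with (5.1), gives the stated generators. ∎

## 6. Proof of Theorem B

**Proposition 6.1.** *For every homomorphism $\lambda:\mathrm{CH}^r(X)\to\mathbb C$ there is $\alpha>0$ such that $|\lambda Z(\xi)|\ll_\lambda\delta(\xi)^\alpha$ for all definite data $\xi$ of rank $r$.*

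*Proof.* We use induction on $r$, the case $r=0$ being trivial. For $y\ge1$ let $G(y)$ be the maximum of $1$ and of the numbers $|\lambda Z(\xi)|$ with $\xi$ definite of rank $r$ and $\delta(\xi)\le y$. It is finite by Lemma 5.1(a).

Let $\xi$ occur, with $\delta(\xi)\le y$. By Lemma 5.1(b), write $\xi=\xi(\nu,u,t)$ with $\delta(\xi')\ll y^{1-1/r}$. Apply Proposition 3.3 to $\lambda(h)\in\mathrm{Mod}_k(N)$. We estimate the terms on its right side.

* We have $\mathrm{Nm}(t)\ll y$, by (5.2) and the lower bound for $\delta(\xi')$.
* The number of components is $|N^\#/N|\ll\delta(\Lambda)\ll\delta(\xi')$. Each component has $O(1)$ exponents with $\mathrm{Tr}\,s\le B'$, since they lie in one coset of $\mathfrak c$.
* A coefficient with $s\neq0$ and $\mathrm{Tr}\,s\le B'$ has absolute value at most $G(C_3y^{1-1/r})$, for a constant $C_3$, by (5.2).
* A coefficient with $s=0$ is zero or equals $-\lambda(\omega Z(\bar\eta))$. Here $\bar\eta$ is definite of rank $r-1$, and its module contains $P'$ with finite index. So $\delta(\bar\eta)\le\delta(\xi')$. By induction, applied to $\lambda(\omega\,\cdot)$, this coefficient is polynomially bounded in $y$.

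Put $\beta=1-\frac1{2r}$. These estimates give a constant $\alpha_1$ such that $G(y)\le y^{\alpha_1}G(y^\beta)$ for all large $y$. Iterating gives $G(y)\ll_\lambda y^{\alpha_1/(1-\beta)}$. ∎

Now let $\xi=(O^r,T,\mu)$ occur, and put $|T|=\mathrm{Tr}(\mathrm{tr}\,T)$. The module of $\bar\xi$ is generated over $\mathbb Z$ by vectors of squared length $O(|T|)$. By Hadamard's inequality, $\delta(\bar\xi)\ll(1+|T|)^{dr}$.

By (5.1) and Proposition 6.1, $\lambda Z(T,\mu)$ therefore grows at most polynomially in $|T|$. The matrices $T$ that occur lie in a lattice and are totally positive semidefinite. So the generating series converges absolutely after applying any $\lambda$. By Theorem A its coefficients span a finite-dimensional space, so it converges absolutely in that space.

This holds for all $L$ and $\Gamma$. By §2.2 it holds for every adelic series as well. Modularity now follows from (II). ∎

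## 7. Proof of Theorem C

Let $F=\mathbb Q$, let $\Gamma$ be neat, and put $\partial=\overline X\smallsetminus X$. We may assume $1\le r\le n$. An element of $\Gamma$ that preserves a definite subspace $U$ acts on it with finite order, and hence trivially. So $\iota_U$ is birational onto its image. Let $\overline X_U$ be the closure of this image.

**Lemma 7.1.** *Let $U$ run through all definite subspaces of dimension $r-1$. The $(n-r)$-dimensional irreducible components of the sets $\overline X_U\cap\partial$ span a finite-dimensional subspace of $\mathrm{CH}_{n-r}(\partial)_{\mathbb Q}$.*

*Proof.* We use the standard description of the boundary [AMRT, Pi]; see also [BZ]. The part $\partial_0$ lying over the zero-dimensional cusps is closed. It is a finite disjoint union of locally closed tori, so its Chow groups are finitely generated.

The complement $\partial\smallsetminus\partial_0$ is a finite disjoint union of varieties $A_J$, indexed by the $\Gamma$-classes of isotropic planes $J\subset V$. Each $A_J$ has a finite cover $\mathcal A=\mathcal U\otimes K$. Here $\mathcal U$ is the universal elliptic curve over an open modular curve, and $K$ is a lattice in $V_0=J^\perp/J$. By the localization sequence, it suffices to prove the assertion after restriction to each $A_J$.

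*Step 1: equations of the components.* Choose a basis $e_1,e_2$ of $J$, and a dual basis $f_1,f_2$ of a complementary isotropic plane. Identify $V_0$ with the orthogonal complement of these four vectors. Points of $D$ are represented by
$$v=f_1+\tau f_2+z-\sigma e_2+(\tau\sigma-Q(z))e_1,\qquad \mathrm{Im}\,\tau>0,\quad z\in V_0\otimes\mathbb C,$$
with $(v,\bar v)=4Q(\mathrm{Im}\,z)-4\,\mathrm{Im}\,\tau\,\mathrm{Im}\,\sigma<0$. Local coordinates along $A_J$ are $(\tau,z,e^{2\pi i\sigma/l})$ for some $l>0$, and $A_J$ is where the last coordinate vanishes.

Keep $(\tau,z)$ in a compact set, and let $x\in L$ have a fixed positive norm. Suppose $(x,v)=0$. The Cauchy–Schwarz inequality in the positive definite space $\{v,\bar v\}^\perp$ gives
$$(x,e_i)^2\le(x,x)\,\frac{2|(e_i,v)|^2}{|(v,\bar v)|}.$$
The right side tends to zero uniformly as $\mathrm{Im}\,\sigma\to\infty$, while $(x,e_i)$ lies in a discrete set. So near the boundary only vectors $x\in J^\perp$ contribute.

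For $x=y+ae_1+be_2$ with $y\in V_0$, the equation $(x,v)=0$ reads $(z,y)+a+b\tau=0$. It does not involve $\sigma$. Since $Q(y)=Q(x)$ is fixed, only finitely many such $x$ give a solution in our compact set.

Apply this to the $\Gamma$-translates of a basis of $U$ contained in $L$. It follows that each component of $\overline X_U\cap A_J$ is the image of a set
$$\{(\tau,z):\ (z,y_i)+a_i+b_i\tau=0\ \text{ for }1\le i\le r-1\},\tag{7.1}$$
with $a_i,b_i\in\mathbb Q$ and $y_i\in V_0$. The $y_i$ are linearly independent because $U$ is definite. After a rational change of the equations, they are part of a basis of $K^\vee$.

*Step 2: classes of the components.* Each $y\in K^\vee$ defines a homomorphism $y:\mathcal A\to\mathcal U$. Over a modular curve of higher level, (7.1) defines the transversal intersection $\bigcap y_i^{-1}(s_i)$, where the $s_i$ are torsion sections.

A torsion section $s$ satisfies $[s]=[0]$ in the rational Picard group. Indeed, a multiple of $[s]-[0]$ is pulled back from the base. Restricting to the zero section shows that it is a multiple of the Hodge class. That class is torsion on an open modular curve, because the discriminant form has no zeros.

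Pushing forward to $\mathcal A$, the class of the image of (7.1) is thus a rational multiple of $\prod_iy_i^*[0]$. By the theorem of the cube, $y\mapsto y^*[0]\in\mathrm{Pic}(\mathcal A)_{\mathbb Q}$ is a polynomial map of degree at most two on $K^\vee$. So these products span a finite-dimensional space. The same is true of their push-forwards to $A_J$. ∎

Let $\mathcal B\subset\mathrm{CH}^r(\overline X)_{\mathbb Q}$ be the image of the space in Lemma 7.1, and put $A=\mathrm{CH}^r(\overline X)_{\mathbb Q}/\mathcal B$.

Let $\dim U=r-1$. Pushing a divisor forward from $X_U$ and taking its closure defines a homomorphism
$$\pi_U:\mathrm{Pic}(X_U)\to A.$$
It is well defined because the closure of the divisor of a rational function differs from its divisor on $\overline X_U$ only by components of $\overline X_U\cap\partial$. The same argument for a rational section of $\overline\omega$ gives $\pi_U(\omega)=\overline\omega\cdot[\overline X_U]$.

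Hence (5.3) holds in $A$, with $\overline Z$ in place of $Z$ and $\pi_U$ in place of $\iota_{U*}$. Proposition 5.2(b) and Corollary 5.3 used only this identity and the fact that the maps $\iota_{U*}$ are homomorphisms. So Corollary 5.3 holds for the classes $\overline Z(\xi)$ in $A$.

The degenerate data span a finite-dimensional space, by the analogue of (5.1) and induction on $r$. As in the proof of Theorem A, all $\overline Z(T,\mu)$ then span a finite-dimensional subspace of $A$. Since $\mathcal B$ is finite-dimensional, so is their span $\overline S\subset\mathrm{CH}^r(\overline X)_{\mathbb Q}$.

Restriction to $X$ maps $\overline S$ onto $\mathrm{SC}^r(X)\otimes\mathbb Q$. By the localization sequence, its kernel has a finite basis of cycles $Y_i$ supported on $\partial$. Choose a linear section $\varsigma$ of the restriction map. Then
$$\varsigma(Z(T,\mu))=\overline Z(T,\mu)+\sum_ia_i(T,\mu)Y_i$$
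with $a_i(T,\mu)\in\mathbb Q$. The generating series of these classes is the image under $\varsigma$ of the generating series on $X$. That series is modular for the Weil representation by [BR]. ∎
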